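\documentclass{amsart}
\usepackage{amsmath,amssymb,esint,enumerate}
\usepackage[letterpaper,margin=1.25in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Rc}{\mathrm{Rc}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\ep}{\varepsilon}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sT}{{\mathcal T}}
\newcommand{\hB}{\widehat B}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title{Removing the noncollapsing assumption for Ricci flow smoothing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Theorems of Martens, Lee--Lee and Huang--Peng produce a Ricci flow from a complete metric whose local curvature concentration is small in terms of an entropy or Sobolev constant. We show that no such constant is needed. In dimension $n\geq3$ it is enough that $\int_{B(x,2)}|\Rm|^{n/2}$ be at most a small dimensional multiple of $\Vol B(x,1)$ for every $x$. The lifespan and the curvature estimate then depend only on $n$. Under an entropy bound, this gives the explicit threshold predicted by Martens. The proof rests on an existence theorem for metrics with spectrally small curvature, and on a Bishop--Gromov inequality at the critical exponent $n/2$ which holds on every complete manifold. As applications, we obtain a gap theorem for $\R^n$ and an $L^{n/2}$ version of the almost flat manifold theorem.
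\end{abstract}

\maketitle

\noindent Mathematics Subject Classification code(s): \textbf{53E20} \emph{Ricci flows}; \textbf{53C21}.

\section{Introduction}

In \cite{Martens}, building on \cite{CCL,CHL}, Martens constructs a Ricci flow with a definite lifespan and with $|\Rm|\leq C_0\ep/t$ from any complete noncompact $(M^n,g)$, $n\geq4$, such that for every $x\in M$,
\begin{equation}\label{old}
\begin{cases}
\Vol_gB_g(x,r)\leq \mathfrak v_0r^n\ \text{ for } r\leq1,\\
\bar\nu(B_g(x,1),g,\tau)\geq-A,\\
\|\Rm\|_{L^{n/2}(B_g(x,1))}\leq\ep\leq\sigma(n,A,\tau,\mathfrak v_0),\\
\inf_M\Rc_g>-\infty.
\end{cases}
\end{equation}
Here $\bar\nu$ is the local entropy of \cite{Wang}. He expected the first and last conditions to be unnecessary, and he predicted the threshold $\sigma\geq C(n)^{-1}e^{-2A/n}$. Lee--Lee \cite{LL} removed the last condition and included $n=3$. Very recently, Huang--Peng \cite{HP} removed the first. Both papers keep the entropy bound, in the equivalent form of a Sobolev inequality, and their constants depend on it in an unspecified way.

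An entropy bound forbids collapsing at all small scales. We show that it can be dropped as well. It suffices to compare the curvature concentration with the volume at a single scale, and this volume may be arbitrarily small. We write
\[
V(x,r)=\Vol_gB_g(x,r),\qquad \theta(x,r)=\frac{V(x,r)}{r^n},\qquad E(x,r)=\int_{B_g(x,r)}|\Rm|_g^{\frac n2}\,dV_g .
\]

\begin{thm}\label{main}
For each $n\geq3$ there are $\delta,T,C_0>0$, depending only on $n$, with the following property. Let $(M^n,g)$ be complete, let $0<\ep\leq\delta$, and suppose that
\begin{equation}\label{hyp}
E(x,2)\leq\ep^{\frac n2}\,V(x,1)\qquad\text{for all }x\in M.
\end{equation}
Then $g$ is the initial metric of a complete Ricci flow $g(t)$, $t\in[0,T]$, and on $M\times(0,T]$,
\begin{equation}\label{conc}
\begin{cases}
|\Rm|_{g(t)}(x)\leq C_0\ep t^{-1},\\
\inj_{g(t)}(x)\geq C_0^{-1}V(x,1)\sqrt t,\\
\int_{B_g(x,1)}|\Rm|_{g(t)}^{n/2}\,dV_{g(t)}\leq(C_0\ep)^{\frac n2}V(x,1),\\
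\big|d_{g(t)}(x,y)^{\frac2n}-d_g(x,y)^{\frac2n}\big|\leq C_0\ep t^{\frac1n}\quad\text{if } d_g(x,y)\leq\sqrt T .
\end{cases}
\end{equation}
Moreover, $V(x,r)\leq(1+C_0\ep)\omega_nr^n$ for all $x\in M$ and $r\leq\sqrt T$.
\end{thm}

In the setting of \eqref{old}, this confirms the predicted threshold. The curvature concentration is also preserved up to a dimensional factor.

\begin{cor}\label{entropy}
For each $n\geq3$ there are dimensional constants $\delta,T,C_0>0$ with the following property. Let $(M^n,g)$ be complete and suppose that, for all $x\in M$,
\[
\bar\nu(B_g(x,1),g,\tau)\geq-A,\qquad \|\Rm\|_{L^{n/2}(B_g(x,1))}\leq\ep,\qquad\text{where }0<\ep\leq\delta e^{-\frac{2A}n}.
\]
Put $R=\min\{\frac12,\sqrt\tau\}$. Then there is a complete Ricci flow on $M\times[0,TR^2]$ starting from $g$, with
\[
|\Rm|_{g(t)}\leq C_0e^{\frac{2A}n}\ep t^{-1},\qquad \inj_{g(t)}\geq C_0^{-1}e^{-A}\sqrt t,\qquad \|\Rm_{g(t)}\|_{L^{n/2}(B_g(x,R),g(t))}\leq C_0\ep .
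\]
\end{cor}

Some comments on the hypotheses are in order.
\begin{itemize}
\item A Sobolev inequality with constant $C_S$ on unit balls gives $V(x,\frac12)\geq c(n)C_S^{-n/2}$. Hence the threshold for existence in \cite[Corollary 1.3]{HP} may be taken to be $\delta(n)/C_S$. Thresholds of this form were known under global hypotheses, for closed manifolds \cite{CWY} and for bounded curvature \cite{CM}.
\item The volume factor in \eqref{hyp} cannot be omitted. The product of a round $S^2$ of radius $\eta$ with a tiny flat torus has arbitrarily small curvature concentration, and its lifespan is $\eta^2/2$.
\item One step of the proof is a compactness argument, so we obtain no numerical value for $\delta(n)$.
\end{itemize}

The proof has two ingredients. The first is a volume comparison with no smallness assumption.

\begin{thm}\label{BG}
Let $(M^n,g)$ be complete, $n\geq3$. For all $0<s\leq R$ and $y\in B_g(x,R)$,
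\[
\theta(x,R)\leq C(n)\big(\theta(y,s)+E(x,2R)\big).
\]
In particular $V(x,R)\leq C(n)\big(1+\int_M|\Rm|^{n/2}dV_g\big)R^n$ for all $x$ and $R$.
\end{thm}

For exponents larger than $n/2$, such comparisons are due to Gallot \cite{Gallot} and Petersen--Wei \cite{PW}, and they involve only the negative part of the Ricci curvature. At the exponent $n/2$ their method loses a power of a logarithm. This loss is real if only the negative part of the curvature is controlled; see Carron \cite{Carron}.

The second ingredient is a more general existence theorem. Call a ball $B_g(x,r)$ \emph{spectrally $\ep$-small} if
\[
\int|\Rm|\,u^2\,dV_g\leq\ep\int\big(|\nabla u|^2+r^{-2}u^2\big)\,dV_g\qquad\text{for all }u\in W_0^{1,2}(B_g(x,r)).
\]

\begin{thm}\label{spectral}
For each $n\geq2$ there are dimensional constants $\delta,T,C_0>0$ with the following property. If $(M^n,g)$ is complete and every unit ball is spectrally $\ep$-small, where $0<\ep\leq\delta$, then there is a complete Ricci flow on $M\times[0,T]$ starting from $g$ with $|\Rm|_{g(t)}\leq C_0\ep t^{-1}$.
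\end{thm}

This hypothesis implies no upper bound on volumes. For $n\geq4$ and small $a>0$, the metric $dy^2+(1+|y|^2)^adz^2$ on $\R^{n-1}\times\R$ has $|\Rm|\leq Ca(1+|y|^2)^{-1}$. By Hardy's inequality in $y$, all its balls are spectrally $Ca$-small, whereas $\theta(0,R)\geq cR^a$.

We give two applications. The first removes the Sobolev constant from the almost flat manifold theorem of Chen--Wei--Ye \cite{CWY}. The second removes it from the characterizations of $\R^n$ in \cite{Martens,LL,HP}.

\begin{thm}\label{rigidity}
For each $n\geq3$ there are dimensional constants $\delta,C_0>0$ such that the following holds for every complete $(M^n,g)$.
\begin{enumerate}[(a)]
\item If $M$ is closed and $\operatorname{diam}(M)^2\big(\fint_M|\Rm|^{n/2}\big)^{2/n}\leq\delta$, then $M$ is diffeomorphic to an infranilmanifold.
\item If $\int_M|\Rm|^{n/2}<\delta^{n/2}\limsup_{R\to\infty}\theta(x_0,R)$ for some $x_0$, then $M$ is diffeomorphic to $\R^n$. Moreover,
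\[
\sup_{x\in M,\,r>0}|\theta(x,r)-\omega_n|\leq C_0\|\Rm\|_{L^{n/2}(M)},\qquad \lim_{r\to\infty}\sup_{x\in M}|\theta(x,r)-\omega_n|=0 .
\]
\end{enumerate}
\end{thm}

Part (b) answers both halves of Question 2 in \cite{Martens}. The half concerning $\ep\to0$ also follows, without a rate, from \cite[Theorem 1.1]{HP}. We leave two questions open.

\medskip
\noindent\textbf{Question 1:} Can the two radii in \eqref{hyp} be taken equal?

\medskip
\noindent\textbf{Question 2:} Does the last assertion of Theorem \ref{BG} hold with $|\Rc|$ in place of $|\Rm|$?

\medskip
Section \ref{secspec} shows that spectral smallness persists along the flow and constructs solutions. Section \ref{secdist} estimates distances and derives a Sobolev inequality when $E/\theta$ is small at \emph{all} scales. Section \ref{secvol} bounds the volume of the set where this smallness fails. The results above are proved in Section \ref{secproofs}.

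Throughout, $M$ is connected and $p=n/2$. The letters $C,c$ denote positive dimensional constants unless stated otherwise. A subscript $t$ refers to $g(t)$, and balls without a subscript refer to $g=g(0)$. We write $a\approx b$ if $cb\leq a\leq Cb$.

\section{Persistence of spectral smallness}\label{secspec}

We use two known facts about a possibly incomplete manifold $X$. The first is the Shrinking Balls Lemma \cite[Corollary 3.3]{ST}. If a Ricci flow on $X$ has $|\Rm|\leq1/t$ and $B_0(x,r)\Subset X$, then, with $\beta=\beta(n)$,
\begin{equation}
B_t(x,r-\beta\sqrt t)\subset B_s(x,r-\beta\sqrt s)\qquad\text{for }0\leq s\leq t.\tag{SBL}
\end{equation}
The second is Hochard's extension lemma, in the form \cite[Proposition 4.2]{LT}. If $(X,h)$ has $|\Rm|\leq r^{-2}$, then there is a Ricci flow on $X\times[0,\alpha_nr^2]$ with $|\Rm|\leq\Lambda_nr^{-2}$ whose initial metric equals $h$ on $\{x:B_h(x,r)\Subset X\}$. Here $\alpha_n\leq1\leq\Lambda_n$ are dimensional.

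Collapsing is handled by the following counting argument from \cite{CGT}.

\begin{lem}[Lifting]\label{lift}
Suppose $B(y,4r)\Subset X$ and $|\Rm|\leq cr^{-2}$ on this ball. Let $m(y,r)$ be the number of $v\in T_yX$ with $|v|<r$ and $\exp_yv=y$. Then $\exp_y$ is at most $m(y,r)$-to-one on $\{|v|<r/2\}$, and $m(y,r)\theta(y,r)\approx1$.
\end{lem}

\begin{proof}
On $\{|v|<2r\}$, the map $\exp_y$ is a local diffeomorphism with Jacobian in $[\frac12,2]$. Lifting a minimizing geodesic from $z$ to $y$ injects the preimages of $z$ in $\{|v|<r/2\}$ into those of $y$ in $\{|v|<r\}$. This gives the first assertion and $m\theta\geq c$. Lifting in the other direction, each $z\in B(y,r)$ has at least $m$ preimages in $\{|v|<2r\}$, so $m\theta\leq C$.
\end{proof}

Suppose a flow has $|\Rm|\leq a/t$ with $a\leq c$, and $B_t(y,4\sqrt t)\Subset X$. Shi's estimates give $|\nabla^j\Rm|(y,t)\leq C_jat^{-1-j/2}$. Also $(\partial_s-\Delta)|\Rm|\leq Ct^{-1}|\Rm|$ weakly for $s\in[t/2,t]$. Apply the Euclidean mean value inequality to the lift of $|\Rm|$ by the exponential map of $g(t)$. By Lemma \ref{lift},
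\begin{equation}\label{MV}
|\Rm|(y,t)\leq C\fint_{t/2}^t\fint_{B_t(y,\sqrt t)}|\Rm|_s\,dV_t\,ds .
\end{equation}

The next lemma is modelled on Perelman's monotonicity of the first eigenvalue of $-4\Delta+\mathcal R$ \cite{Perelman}, where $\mathcal R$ is the scalar curvature. We use $-\Delta-\ep^{-1}|\Rm|$ instead. The eigenfunction equation then makes the Hessian term large enough to absorb the reaction term in the evolution of $|\Rm|$.

\begin{lem}[Persistence]\label{persist}
There is $C_1=C_1(n)\geq1$, and for each $\Lambda\geq1$ there are $\ep_0,T_0\in(0,1)$ depending on $n$ and $\Lambda$, with the following property. Let $g(t)$, $t\in[0,T']$, $T'\leq T_0$, be a smooth Ricci flow on $X$ with $|\Rm|\leq\Lambda\ep/t$, where $\ep\leq\ep_0$. Suppose $B_0(x,1)\Subset X$ is spectrally $\ep$-small. Then for $0<t\leq T'$,
\begin{equation}\label{form}
\int|\Rm|\,u^2\,dV_t\leq\ep\int\big(|\nabla u|^2+5u^2\big)\,dV_t\qquad\text{for all }u\in W^{1,2}_0(B_t(x,\tfrac12)),
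\end{equation}
and $|\Rm|(x,t)\leq C_1\ep/t$.
\end{lem}

\begin{proof}
We assume $\Lambda\ep_0\leq c$, and write $C_\Lambda$ for constants depending only on $n$ and $\Lambda$. Let $\Gamma=\Gamma(n,\Lambda)\geq4$ be chosen below, and take $T_0$ small in terms of $\Gamma$. Set
\[
\phi=(1-d_t(x,\cdot)-\beta\sqrt t)_+,\qquad \Omega_t=\{\phi>\Gamma\sqrt t\},
\]
\[
W=t^{-1}e^{\Gamma-\phi/\sqrt t},\qquad P=(1+\ep^{-2}|\Rm|^2)^{1/2}.
\]
On the ball $\Omega_t$ we have $W\leq1/t$ and $|\nabla W|\leq W/\sqrt t$. The evolution of $|\Rm|^2$, Kato's inequality and Shi's estimates give
\begin{equation}\label{Pbounds}
(\partial_t-\Delta)P\leq C|\Rm|P,\qquad tP+t^{3/2}|\nabla P|+t^2|\partial_tP|\leq C_\Lambda\qquad\text{on }\Omega_t .
\end{equation}
Let $\lambda(t)$ be the first Dirichlet eigenvalue of $-\Delta_t-P+W$ on $\Omega_t$. The hypothesis and the smoothness of the flow give $\liminf_{t\to0}\lambda(t)\geq-2$.

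Fix $t$ and let $u>0$ be the first eigenfunction, with $\int u^2dV_t=1$. For $s\leq t$, (SBL) shows that $\Omega_t\subset\Omega_s$ and that, on $\Omega_t$,
\[
W(\cdot,s)\leq\overline W(\cdot,s):=s^{-1}e^{\Gamma-\phi(\cdot,t)/\sqrt s},\qquad \partial_s\overline W\geq(\tfrac\Gamma2-1)s^{-1}\overline W .
\]
Let $J(s)$ be the Rayleigh quotient of $u$ at time $s$, computed with $\overline W$ in place of $W$. Then $\lambda(s)\leq J(s)$ and $\lambda(t)=J(t)$.

\begin{claim}\label{Jclaim}
If $\Gamma$ is large and $-4\leq\lambda(t)\leq0$, then $J'(t)\geq-32$.
\end{claim}

\begin{proof}[Proof of claim]
Put $q=P-W+\lambda$, $f=\log u$ and $I=t^{-1}\int Wu^2$. Then $-\Delta u=qu$. Since $q$ is Lipschitz, $u\in C^2\cap W^{3,2}_{loc}$. We have
\begin{equation}\label{Jprime}
J'(t)\geq(\tfrac\Gamma2-1)I+\int\Big(2\Rc(\nabla u,\nabla u)-\mathcal R\,(|\nabla u|^2-qu^2)-u^2\partial_tP\Big).
\end{equation}
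Testing the equation with $Wu$ gives $\int W|\nabla u|^2=\int qWu^2-\int u\langle\nabla W,\nabla u\rangle$. Hence
\begin{equation}\label{agmon}
\int W|\nabla u|^2\leq C_\Lambda I .
\end{equation}
Let $\chi=\min\{1,(\phi/\sqrt t-\Gamma-1)_+\}$. It has compact support in $\Omega_t$, and $|\nabla\chi|\leq t^{-1/2}$. Where $\chi<1$ we have $1/t\leq e^2W$. So by \eqref{Pbounds} and \eqref{agmon}, inserting $\chi^2$ into the integral in \eqref{Jprime} changes it by at most $C_\Lambda I$. For the same reasons,
\[
-\int\chi^2u^2\Delta P=\int\langle\nabla P,\nabla(\chi^2u^2)\rangle\geq2\int\chi^2u^2\langle\nabla q,\nabla f\rangle-C_\Lambda I .
\]
Since $\Delta f+|\nabla f|^2=-q$, Bochner's formula reads
\[
\operatorname{div}\big(u^2\,\nabla^2f(\nabla f)\big)=u^2\big(|\nabla^2f|^2+\Rc(\nabla f,\nabla f)-\langle\nabla q,\nabla f\rangle\big).
\]
Multiplying by $2\chi^2$ and integrating gives
\[
2\int\chi^2u^2\langle\nabla q,\nabla f\rangle\geq\int\chi^2u^2\big(|\nabla^2f|^2+2\Rc(\nabla f,\nabla f)\big)-4\int|\nabla\chi|^2|\nabla u|^2 ,
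\]
and the last integral is at most $C_\Lambda I$. Put $Q=P+|\nabla f|^2$ and $b=W-\lambda\geq0$. Then $|q|\leq Q+b$ and $|\Rm|\leq\ep Q$. Altogether,
\[
J'(t)\geq(\tfrac\Gamma2-C_\Lambda)I+\int\chi^2u^2\big(|\nabla^2f|^2-C\ep Q(Q+b)\big).
\]
Now $-\Delta f=Q-b$, so $|\nabla^2f|^2\geq\frac1{2n}Q^2-\frac1nb^2$. For small $\ep_0$, the last bracket is therefore at least $-b^2\geq-2W/t-32$. Thus $J'(t)\geq(\frac\Gamma2-C_\Lambda)I-32$, with $C_\Lambda$ independent of $\Gamma$.
\end{proof}

Take $T_0\leq1/33$. Suppose $\lambda(t)\leq-3-33t$ at some time, and let $t_*>0$ be the infimum of such times. Whenever $\lambda(t)\leq0$ and $t/2\leq s\leq t$, we have $\lambda(s)\leq J(s)\leq\lambda(t)+C'(t-s)$, where $C'$ depends on the flow. It follows that $\lambda(t_*)=-3-33t_*$. The function $J$ associated with $t_*$ satisfies $J(s)>-3-33s$ for $s<t_*$. So $J'(t_*)\leq-33$, contrary to Claim \ref{Jclaim}.

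Hence $\lambda\geq-4$. For small $T_0$, the ball $B_t(x,\frac12)$ lies in $\Omega_t$ and $W\leq1$ on it. This proves \eqref{form}.

Finally, apply \eqref{form} at times $s\in[t/2,t]$ to a cutoff function of $B_t(x,2\sqrt t)$. By Bishop--Gromov, $\fint_{B_t(x,\sqrt t)}|\Rm|_s\,dV_t\leq C\ep/t$. The constant is dimensional because $\Lambda\ep\leq c$. Now use \eqref{MV}.
\end{proof}

From now on we fix $\Lambda=2\Lambda_nC_1$ and the corresponding $\ep_0,T_0$, decreasing $\ep_0$ so that $a_0:=C_1\ep_0\leq\alpha_n$. We construct flows by the iteration of Hochard \cite{Hochard} and Simon--Topping \cite{ST2}.

\begin{prop}[Partial flows]\label{partial}
There is $L=L(n)\geq1$ with the following property. Let $(M,g)$ be complete, and let $\rho\geq0$ be $1$-Lipschitz or identically $\infty$. Suppose $B(x,r)$ is spectrally $\ep$-small whenever $0<r\leq\rho(x)$, where $\ep\leq\ep_0$. Then there is a smooth Ricci flow on $\{(x,t):\rho(x)>L\sqrt t\}$ starting from $g$. For each integer $N\geq0$ it satisfies
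\[
|\Rm|(x,t)\leq C_1\max\{\ep,2^{-N}\ep_0\}\,t^{-1}\qquad\text{if }\rho>L\sqrt t\text{ on }\overline B(x,NL\sqrt t).
\]
\end{prop}

\begin{proof}
First let $\rho$ have compact support. Put $t_k=2^kt_0$ and $U_k=\{\rho>L'\sqrt{t_k}\}$, with $L'$ large and dimensional. We construct by induction a flow on $U_k\times[0,t_k]$ with $|\Rm|\leq a_0/t$. For $k=0$ and any sufficiently small $t_0$, use the extension lemma on a large ball.

Given the flow on $U_k$, apply the extension lemma to $(U_k,g(t_k))$ with $r^2=t_k/a_0$. By (SBL), this continues the flow to time $t_{k+1}$ on
\[
U_k'=\{\rho>(L'+a_0^{-1/2}+\beta)\sqrt{t_k}\},
\]
with $|\Rm|\leq\Lambda\ep_0/t$. If $L'$ is large, then $B(x,\sqrt{t_{k+1}/T_0})\Subset U'_k$ for all $x\in U_{k+1}$. Lemma \ref{persist}, rescaled to this ball, restores the bound $a_0/t$ at $x$. This completes the induction.

In general, apply this to $\min\{\rho,(j-d(x_0,\cdot))_+\}$, and let $j\to\infty$ and $t_0\to0$. The bound $a_0/t$ gives local bounds on the curvature and its derivatives up to $t=0$, by \cite[Corollary 3.2]{Chen} and \cite[Theorem 14.16]{Chow}. So a subsequence converges smoothly on $\{\rho>L\sqrt t\}$, where $L=2L'>T_0^{-1/2}$. This proves the case $N=0$.

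Put $\ep_N=\max\{\ep,2^{-N}\ep_0\}$. If the estimate holds for $N$ and $(x,t)$ satisfies the condition for $N+1$, then $|\Rm|_s\leq C_1\ep_N/s\leq\Lambda\ep_{N+1}/s$ on $B(x,L\sqrt t)\times(0,t]$. Lemma \ref{persist} on $B(x,\sqrt{t/T_0})$, applied with $\ep_{N+1}$, gives the estimate for $N+1$.
\end{proof}

\section{Distance distortion and Sobolev constants}\label{secdist}

From here on $n\geq3$. Put $\sK(x,r)=(E(x,r)/\theta(x,r))^{2/n}$. For $D\geq1$, call $B(x,r)$ \emph{$D$-regular} if
\[
\|u\|_{L^{2n/(n-2)}}^2\leq D\,\theta(x,r)^{-\frac2n}\int\big(|\nabla u|^2+r^{-2}u^2\big)\,dV_g\qquad\text{for all }u\in W_0^{1,2}(B(x,r)).
\]
By H\"older's inequality, such a ball is spectrally $D\sK(x,r)$-small. For $s\leq r$, testing with a cutoff function shows that $w(s)=\theta(x,s)/\theta(x,r)$ satisfies $w(s/2)^{1-2/n}\leq CDw(s)$. The usual iteration of this inequality yields
\begin{equation}\label{regBG}
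\theta(x,r)\leq CD^{\frac n2}\,\theta(x,s)\qquad\text{for }s\leq r .
\end{equation}

Fix a dimensional $T_1<\min\{T_0,L^{-2}\}$ with $(\beta+16)\sqrt{T_1}\leq\frac1{100}$. In the next lemma, (a) is a local energy estimate of the kind used in \cite{CCL,LL,HP}. Part (b) should be compared with \cite[Lemma 3.1]{HP}, where curvature is also integrated over a tube around a geodesic.

\begin{lem}[Distortion]\label{distortion}
Let $g(t)$, $t\in[0,T_1]$, be a Ricci flow on $X$ with $|\Rm|\leq C_1\ep/t$. Suppose $B(x,1)\Subset X$ is $D$-regular and $D\sK(x,1)\leq\ep$, with $\ep$ small in terms of $n$ and $D$. Then the following hold for $0<t\leq T_1$, where $C_D$ depends only on $n$ and $D$.
\begin{enumerate}[(a)]
\item $\int_{B_t(x,1/6)}|\Rm|^p\,dV_t+\int_0^t\int_{B_s(x,1/6)}|\Rm|^{p+1}dV_s\,ds\leq C\ep^pV(x,1)$.
\item $|d_t(x,y)^{2/n}-d_0(x,y)^{2/n}|\leq C_D\ep t^{1/n}$ if either distance is at most $\frac1{10}$.
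\item If $\frac14\sqrt t\leq r\leq4\sqrt t$, then $V(x,r)$, $\Vol_tB(x,r)$ and $V_t(x,r)$ agree up to a factor $1+C_D\ep$.
\item For $r=\sqrt t$ and Lipschitz $u$, with $\bar u$ its mean over $B(x,r)$,
\[
\fint_{B(x,r)}|u-\bar u|\,dV_0\leq Cr\Big(\fint_{B(x,4r)}|\nabla u|_0^{7/4}\,dV_0\Big)^{4/7}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: comparison of $g(0)$ and $g(t)$ on average.} Let $\Theta=\exp(C\int_0^t|\Rm|_s\,ds)$, with $C$ chosen so that $dV_0/dV_t$ and $|\nabla u|_0/|\nabla u|_t$ always lie in $[\Theta^{-1},\Theta]$. Let $z\in B_t(x,\frac14)$ and $B=B_t(z,8\sqrt t)$. For $s\leq t$, the metrics $g(s)$ and $g(t)$ agree up to a factor $(t/s)^{C\ep}$, and $B_t(z,16\sqrt t)\subset B_s(x,\frac12)$. Applying \eqref{form} at time $s$ to a cutoff function of $B_t(z,16\sqrt t)$ gives
\[
\fint_B|\Rm|_s\,dV_t\leq C\ep t^{-1}(t/s)^{C\ep}.
\]
Differentiating $\exp(20C\int_s^t|\Rm|)$ in $s$ shows that $\Theta^{20}-1\leq C\int_0^t(t/s)^{C\ep}|\Rm|_s\,ds$. Therefore
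\begin{equation}\label{Theta}
\fint_{B_t(z,8\sqrt t)}(\Theta^{20}-1)\,dV_t\leq C\ep .
\end{equation}
In particular $\Vol_0B_t(z,\sqrt t)\approx V_t(z,\sqrt t)$. These balls lie in $B(x,1)$, so a maximal disjoint family of them shows that
\begin{equation}\label{upper}
V_t(x,\tfrac14)\leq CV(x,1).
\end{equation}
Next insert a $g(t)$-cutoff function of $B_t(z,2\sqrt t)$ into the Sobolev inequality of $g(0)$. By \eqref{Theta}, $V_t(z,\sqrt t)^{1-2/n}\leq CDV(x,1)^{-2/n}t^{-1}V_t(z,\sqrt t)$. That is,
\begin{equation}\label{lower}
V_t(z,\sqrt t)\geq C_D^{-1}V(x,1)\,t^{p}.
\end{equation}

\emph{Step 2: proof of (a).} Let $\phi=\min\{1,20(\frac14-d_t(x,\cdot)-\beta\sqrt t)_+\}$. It is nonincreasing in $t$ and equals $1$ on $B_t(x,\frac16)$. The function $w=(|\Rm|^2+\xi)^{1/2}$, $\xi>0$, satisfies $(\partial_t-\Delta)w\leq C|\Rm|w$. Since $p>1$, integration by parts gives
\[
\frac d{dt}\int w^p\phi^{2n}\leq-c\int|\nabla(w^{p/2}\phi^n)|^2+C\int|\Rm|w^p\phi^{2n}+C\int w^p\phi^{2n-2}.
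\]
Use \eqref{form} with $u=w^{p/2}\phi^n$ and let $\xi\to0$. In the integrated sense,
\begin{equation}\label{energy}
\frac d{dt}\int|\Rm|^p\phi^{2n}+\int|\Rm|^{p+1}\phi^{2n}\leq C\int|\Rm|^p\phi^{2n-2}.
\end{equation}
Split the last integral according to whether $\phi^2\geq\sqrt t$. By the curvature bound and \eqref{upper}, it is at most $t^{-1/2}\big(\int|\Rm|^p\phi^{2n}+C\ep^pV(x,1)\big)$. Gr\"onwall's inequality gives (a).

\emph{Step 3: proof of (b).} Let $\gamma$ be a minimizing $g(t)$-geodesic from $x$ to $y$, of length $\ell\leq\frac18$. Any point lies in $B_t(\gamma(\varsigma),\sqrt t)$ only for $\varsigma$ in a set of length at most $2\sqrt t$. All these balls lie in $B_s(x,\frac16)$ for $s\leq t$. Hence \eqref{MV}, \eqref{lower} and (a) give $\int_\gamma|\Rm|^p\leq C_D\ep^pt^{\frac12-p}$. For almost every $t$, H\"older's inequality then gives
\[
\Big|\frac d{dt}d_t(x,y)\Big|\leq C\int_\gamma|\Rm|\leq C_D\,\ep\,\ell^{1-\frac2n}t^{\frac1n-1}.
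\]
So $|\frac d{dt}d_t^{2/n}|\leq C_D\ep t^{\frac1n-1}$ as long as $d_t\leq\frac18$. For small $\ep$, this condition holds on all of $[0,T_1]$ once $d_t\leq\frac1{10}$ at one time. Integration gives (b).

\emph{Step 4: proof of (c) and (d).} By (b), $B(x,r)$ lies between the balls $B_t(x,(1\pm C_D\ep)r)$. Bishop--Gromov for $g(t)$ and \eqref{Theta} give (c). For (d), let $B=B_t(x,2r)$, so that $B(x,r)\subset B\subset B(x,4r)$. Since $\Rc_t\geq-r^{-2}$, the $L^{3/2}$ Poincar\'e inequality holds on $(B,g(t))$ with constant $Cr$; see \cite[Section 5.6]{SC}. Take all means and norms on $B$ with respect to the normalized measure $dV_t$. H\"older's inequality gives
\[
\|(u-u_B)\Theta\|_1\leq\|\Theta\|_3\|u-u_B\|_{3/2}\leq Cr\big\||\nabla u|_t\big\|_{3/2}\leq Cr\big\|\Theta^{-4/7}|\nabla u|_0\big\|_{7/4}\,\|\Theta^{11/7}\|_{21/2}.
\]
The norms of $\Theta$ are bounded by \eqref{Theta}, and $\Theta^{-1}dV_t\leq dV_0\leq\Theta\,dV_t$. Together with (c), this proves (d).
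\end{proof}

The constant in (d) does not depend on $D$. This allows us to dispense with the Sobolev hypothesis.

\begin{prop}\label{selfimprove}
There are dimensional constants $D,\delta_1,c_0>0$, with $c_0\leq1$, such that the following holds. If $(M,g)$ is complete and $\sK(y,s)\leq\delta_1$ for all $y\in B(x,R)$ and $s\leq R$, then $B(x,s)$ is $D$-regular for all $s\leq c_0R$.
\end{prop}

\begin{proof}
We choose $D$ below, and then a large integer $N=N(n,D)$. Set $\delta_1=2^{-N}/D$, $L_1=N/2+10$ and $c_0=1/(3L_1)$. Let $r_*(y)$ be the supremum of those $r$ for which $B(y,s)$ is $D$-regular for all $s\leq r$. If $D$ is large, $r_*$ has a positive lower bound on each compact set.

Suppose $r_*(x)<c_0R$. Starting from $y=x$, replace $y$ by a point $z\in B(y,L_1r_*(y))$ with $r_*(z)\leq r_*(y)/2$, as long as one exists. The process stays in $B(x,2L_1r_*(x))$, so it stops. At the final point $y$, rescale so that $r_*(y)=2$. Then every ball $B(z,s)$ with $z\in B(y,N+20)$ and $s\leq1$ is $D$-regular and has $D\sK(z,s)\leq2^{-N}$.

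Apply Proposition \ref{partial} with $\rho=\min\{1,(N+20-d(y,\cdot))_+\}$. We obtain a flow on $B(y,12)\times[0,T_1]$ with $|\Rm|\leq C_12^{-N}/t$. Thus Lemma \ref{distortion} applies at each $z\in B(y,10)$, with $\ep=2^{-N}$ and $C_D\ep\leq1$.

The number $m_t(z,\sqrt t)$ of Lemma \ref{lift} is nondecreasing in $t$. Indeed, a geodesic loop at $z$ of length $\ell<\sqrt t$ has no conjugate points, so it continues uniquely in $t$ by the implicit function theorem. Its length satisfies $|\ell'|\leq C\ep\ell/t$, so $\ell/\sqrt t$ decreases. The loop therefore persists, and distinct loops stay distinct. By Lemmas \ref{lift} and \ref{distortion}(c), we conclude that
\[
V(z,s)\geq c\,(s/r)^nV(z,r)\qquad\text{for }z\in B(y,10),\ s\leq r\leq\sqrt{T_1}.
\]
By \cite[Theorem 5.1]{HK}, this volume bound and the Poincar\'e inequality of Lemma \ref{distortion}(d) imply
\[
\Big(\fint_{B(z,r_0)}|u-\bar u|^{\frac{2n}{n-2}}\Big)^{\frac{n-2}n}\leq C\fint_{B(z,20r_0)}|\nabla u|^2
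\]
for all $z\in B(y,4)$ and a small dimensional $r_0$. By doubling, $B(y,4)$ is covered by at most $C$ of the balls $B(z,r_0)$, and each has volume $\approx V(y,4)$. Summing, $B(y,s)$ is $D'$-regular for $1\leq s\leq4$, where $D'$ is dimensional and independent of $D$. The choice $D\geq D'$ contradicts $r_*(y)=2$.
\end{proof}

We now fix this $D$ and write \emph{regular} for $D$-regular.

\section{Volume of the irregular set}\label{secvol}

Let $d$ be the distance to a closed set. If $|\Rm|\leq\ep d^{-2}$, Laplacian comparison allows the flux of $d^{1-n}\nabla d$ to grow like $d^{C\ep}$. We show that this growth does not accumulate. Where the flux is almost conserved, the level sets are close to spherical space forms, and the flux is determined by the order of their fundamental group. Everywhere else a definite fraction of the flux is lost. Necks of this kind are familiar from \cite{AC,TV}, but here the order of the group is unbounded.

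We shall mollify functions $w$ at radius $r$ by the formula $y\mapsto\int_{T_yM}w(\exp_y(rv))\,\varpi(v)\,dv$. Here $\varpi$ is a smooth radial kernel of integral $1$, supported in the unit ball. This operation commutes with lifting by an exponential map. Thus, where $r^2|\Rm|$ is small and $r^{2+j}|\nabla^j\Rm|$ is bounded for $j\leq j_0$, the derivatives of order $j\leq j_0-2$ of the result are bounded by $Cr^{-j}\sup|w|$.

Let $(M^n,h)$ be complete, let $Z\subset M$ be closed and nonempty, and let $d=\dist_h(\cdot,Z)$. On $M\setminus Z$, put $d\nu=d^{-n}dV_h$, and let $\hB$ denote balls of the complete metric $\hat h=d^{-2}h$.

\begin{prop}[Flux]\label{flux}
For $n\geq3$ and $\kappa>0$ there is $\ep=\ep(n,\kappa)>0$ with the following property. Suppose $|\nabla^j\Rm|_h\leq\ep d^{-2-j}$ on $M\setminus Z$ for $0\leq j\leq6$. Then every Lipschitz $\phi\geq0$ with compact support in $M\setminus Z$ satisfies
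\[
\int d^{1-n}\langle\nabla d,\nabla\phi\rangle\,dV_h\geq-\kappa\int\osc_{\hB(y,60)}\phi\;d\nu(y).
\]
\end{prop}

\begin{proof}
Bishop--Gromov on the balls $B_h(y,d(y)/2)$ and chaining give
\begin{equation}\label{nudouble}
\nu(\hB(y,R))\leq C(n,R)\,\nu(\hB(y,\tfrac1{100})).
\end{equation}
Apply the second variation formula to linear multiples of parallel fields along a minimizing geodesic from $Z$. This gives $\nabla^2(d^2/2)\leq(1+\ep)h$ in the barrier sense. Hence
\[
\mu:=-\operatorname{div}(d^{1-n}\nabla d)=d^{-n}\big(n-\Delta(d^2/2)\big)
\]
is a signed Radon measure, and $\mu':=\mu+n\ep\nu\geq0$. Call $y$ \emph{$\eta$-quiet} if $\mu'(\hB(y,10))\leq\eta\,\nu(\hB(y,1))$.

By mollifying indicator functions, choose a partition of unity $\{\xi_k\}_{k\in\mathbb Z}$ subordinate to the sets $\{2^{k-2}<d<2^{k+2}\}$, with $|\nabla^j\xi_k|\leq C2^{-jk}$ for $j\leq3$. Let $w_k$ be the mollification of $d^2$ at radius $2^k/100$, using a signed kernel with $\int|v|^2\varpi=0$. On $\R^n$ such a kernel reproduces quadratic polynomials. Put $f=\frac12\log\sum_k\xi_kw_k$ wherever the sum is positive.

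\begin{claim}\label{neck}
For each $\alpha>0$ there is $\eta(\alpha)>0$ with the following property. If $\ep\leq\eta(\alpha)$ and $y$ is $\eta(\alpha)$-quiet, then on $\hB(y,8)$,
\[
|f-\log d|\leq\alpha,\qquad |d\,\nabla f-\nabla d|\leq\alpha\ \text{ a.e.},
\]
and the level sets of $f$ have sectional curvatures between $(1-\alpha)d^{-2}$ and $(1+\alpha)d^{-2}$.
\end{claim}

\begin{proof}[Proof of claim]
Otherwise there is a sequence of examples with $\ep,\eta\to0$, and points $y'\in\hB(y,8)$ at which the conclusion fails. Rescale so that $d(y')=1$, and lift by $\exp_{y'}$ to the ball of radius $\frac1{20}$. The lifted metrics converge to the Euclidean one. By Lemma \ref{lift} and \eqref{nudouble}, the lift of $\mu'$ has mass at most $C\eta$.

A subsequence of the lifts of $d^2$ converges uniformly to a function $w$ with $\nabla^2w\leq2\,\mathrm{Id}$ and $\Delta w=2n$. Thus $w(v)=|v-v_0|^2+a$. Gradients of uniformly semiconcave functions converge wherever the limit is differentiable. So $|\nabla w|^2=4w$, which forces $a=0$ and $|v_0|=1$. Near the origin, the lifts of $\sum\xi_kw_k$ converge to $w$ in $C^2$. By the Gauss equation, the conclusion holds at $y'$ far along the sequence, a contradiction.
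\end{proof}

Let $\alpha$ be small and let $y$ be as in the claim. Let $\Sigma_y$ be the component through $y$ of the level set of $f$. Since $n-1\geq2$, Myers' argument shows that $\Sigma_y$ is a closed manifold contained in $\hB(y,4)$. Flowing it by $\nabla f/|\nabla f|^2$ for times in $(-3,3)$ sweeps out a product region between $\hB(y,1)$ and $\hB(y,8)$. Write $\Sigma^s$ for the slice on which $f=s$.

By Bishop's inequality, and by Klingenberg's injectivity radius estimate with G\"unther's inequality, the universal cover of $\Sigma^s$ has volume $(1+O(\alpha))|S^{n-1}|e^{(n-1)s}$. Put $\vartheta=|S^{n-1}|/|\pi_1(\Sigma_y)|$. For almost every $s$ with $|s-f(y)|<3$, we obtain
\begin{equation}\label{locked}
F(s):=\int_{\Sigma^s}d^{1-n}\Big\langle\nabla d,\frac{\nabla f}{|\nabla f|}\Big\rangle=(1+O(\alpha))\,\vartheta .
\end{equation}
By the coarea formula, the region between $\Sigma^s$ and $\Sigma^{s'}$, $s<s'$, has $\nu$-measure $(1+O(\alpha))\vartheta(s'-s)$. For almost all $s,s'$, its $\mu$-measure is $F(s)-F(s')$. Also $\nu(\hB(y,1))\approx\vartheta$ by \eqref{nudouble}.

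Fix a dimensional $\alpha_0\leq\frac1{100}$ for which all this holds with the factors $1+O(\alpha_0)$ in $[\frac12,2]$, and put $\eta_0=\eta(\alpha_0)$. A \emph{tube} is a region $U\cong\Sigma\times(a,b)$, with $a,b$ finite, which is swept out by closed level components under the above flow and consists of $\eta_0$-quiet points. Its slices are diffeomorphic, so they share one value $\vartheta=\vartheta_U$.

\begin{claim}\label{tube}
Given $\alpha\leq\alpha_0$, if $\ep$ is small in terms of $n$ and $\alpha$, then $\mu(U)\geq-C\alpha\vartheta_U$ for every tube $U$.
\end{claim}

\begin{proof}[Proof of claim]
Take $\ell$ large in terms of $\eta(\alpha)$, and assume $\ep\leq\eta(\alpha)$ and $2n\ep\ell\leq\alpha$. A subtube of length at most $\ell$ has $\mu\geq-\alpha\vartheta$. It also has $\mu'\leq3\vartheta$, since $0\leq F\leq2\vartheta$. We may therefore assume $b-a>2\ell$.

A subtube of length $\ell$ contains at least $\ell/30-1$ disjoint balls $\hB(y,10)$, and $\nu(\hB(y,1))\geq c\vartheta$ for each. For large $\ell$, one of the centers must be $\eta(\alpha)$-quiet. By \eqref{locked}, there are generic $s\in(a,a+\ell)$ and $s'\in(b-\ell,b)$ with $|F(s)-F(s')|\leq C\alpha\vartheta$. Cutting $U$ at $s$ and $s'$ proves the claim.
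\end{proof}

Now let $\Omega\Subset M\setminus Z$ be open. Let $\partial^*\Omega$ be the set of $y$ for which $\hB(y,60)$ meets both $\Omega$ and its complement. It suffices to prove
\begin{equation}\label{setflux}
\mu(\Omega)\geq-\kappa\,\nu(\partial^*\Omega),
\end{equation}
since we can then take $\Omega=\{\phi>s\}$ and integrate over $s>0$.

In the rest of the proof, distances refer to $\hat h$. Let $\sB$ be the set of points which lie outside $\Omega$ or are not $\eta_0$-quiet. Let $G$ be the open set of points at distance more than $30$ from $\sB$. Then $\bigcup_{y\in G}\Sigma_y$ is open and stays at distance more than $26$ from $\sB$. Flowing each slice for as long as it remains in this set decomposes the set into disjoint tubes $\Sigma\times(a,b)$. Let $\sT$ be the union of those with $b-a>1$, and let $\Omega'$ be the set of points of $\Omega$ at distance less than $40$ from $\sB$.

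In each tube the flow extends to the end slice $\Sigma^a$, which misses $G$ by maximality. So the part of the tube where $f<a+1$ lies in $\Omega'$. Consequently
\[
\Omega\setminus\sT\subset\Omega',\qquad \sum_{U\subset\sT}\vartheta_U\leq2\nu(\Omega').
\]
Each point of $\Omega'\setminus\partial^*\Omega$ is within $40$ of a point $y'$ which is not $\eta_0$-quiet and has $\hB(y',10)\subset\Omega\setminus\sT$. Choose a maximal disjoint family of these balls. By \eqref{nudouble},
\[
\nu(\Omega')\leq\nu(\partial^*\Omega)+C\eta_0^{-1}\mu'(\Omega\setminus\sT).
\]
On the other hand, Claim \ref{tube} gives
\[
\mu(\Omega)\geq\mu'(\Omega\setminus\sT)-n\ep\nu(\Omega')-C\alpha\sum_{U\subset\sT}\vartheta_U\geq\mu'(\Omega\setminus\sT)-C\alpha\nu(\Omega').
\]
For $\alpha$ small in terms of $\eta_0$ and $\kappa$, the last two displays imply \eqref{setflux}.
\end{proof}

We apply this to a smoothing of an arbitrary complete manifold $(M,g)$. Let $N$ be a large dimensional integer, to be fixed in the next proof, and let $\delta_2=2^{-N}/D\leq\delta_1$. Define
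\[
s_0(z)=\inf\{s>0:\sK(z,s)\geq\delta_2\},\qquad \rho(y)=\inf_{z\in M}\big(100s_0(z)+d_g(y,z)\big).
\]
The function $s_0$ is positive and lower semicontinuous. So $\rho$ is either identically $\infty$, or positive and $1$-Lipschitz. We have $\sK(z,s)\leq\delta_2$ for $s\leq\rho(z)/100$. Put $c_1=c_0/200$. By Proposition \ref{selfimprove},
\begin{equation}\label{rhoreg}
B(y,s)\text{ is regular and }D\sK(y,s)\leq2^{-N}\qquad\text{for }s\leq c_1\rho(y).
\end{equation}
In particular, by \eqref{regBG}, the volume is doubling at these scales.

\begin{prop}\label{weak}
There is a dimensional $C_2\geq1$ such that, for every $r>0$ and every compact $K\subset\{\rho\leq r\}$,
\[
\Vol_gK\leq C_2r^n\int_{\{\dist_g(\cdot,K)\leq C_2r\}}|\Rm|^{\frac n2}\,dV_g .
\]
\end{prop}

\begin{proof}
We may assume $K\neq\emptyset$. Let $Z=\{\rho=100s_0\}$, a closed set. The infimum defining $\rho(y)$ is attained at a point of $Z$, so $\dist_g(\cdot,Z)\leq\rho$. For $z\in Z$, continuity of $\sK$ gives
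\begin{equation}\label{source}
\theta(z,s_0(z))=\delta_2^{-p}E(z,s_0(z)).
\end{equation}

\emph{Step 1: smoothing.} In this step the constants do not depend on $N$. Apply Proposition \ref{partial} to $c_1\rho$, with $\ep=2^{-N}$. The flow has $|\Rm|\leq C_12^{-N}/t$ where $c_1\rho>(N+1)L\sqrt t$. By \eqref{rhoreg}, Lemma \ref{distortion} applies after rescaling to the ball of radius $c_1\rho(y)/(2(N+1)L)$ about any $y$. Choose $\sigma=c/N$ so small that this covers all times $t\leq(8\sigma\rho(y))^2$.

For $k\in\mathbb Z$, mollify the indicator function of $\{2^{k-1}\leq\sigma\rho\leq2^{k+1}\}$ at radius $2^k$, using $g(4^k)$ and a nonnegative kernel. Normalizing gives a partition of unity $\{\chi_k\}$ subordinate to the sets $\{2^{k-2}<\sigma\rho<2^{k+2}\}$. Define
\[
h=\sum_k\chi_k\,g(4^k),\qquad \varrho=\sum_k\chi_k2^k\in[\tfrac14\sigma\rho,4\sigma\rho].
\]
By Shi's estimates, the metrics which occur near $y$ are $C2^{-N}$-close to $g(\varrho(y)^2)$ in $C^8$, at the scale $\varrho(y)$. The $\chi_k$ are bounded in $C^8$ at that scale. Therefore
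\[
|\nabla\varrho|_h\leq C,\qquad|\nabla^j\Rm|_h\leq C2^{-N}\varrho^{-2-j}\quad(0\leq j\leq6).
\]
Put $B^y=B_g(y,\varrho(y))$. Lemma \ref{distortion}(b),(c) gives
\begin{equation}\label{coarse}
B_h(y,\tfrac12\varrho(y))\subset B^y\subset B_h(y,2\varrho(y)),\qquad \Vol_gB^y\approx\Vol_hB^y .
\end{equation}
Cutting curves into pieces of length about $\varrho$, we deduce
\begin{equation}\label{coarsedist}
d_h(y,y')+\varrho(y)\approx d_g(y,y')+\varrho(y).
\end{equation}
Hence $h$ is complete, and $d:=\dist_h(\cdot,Z)\leq C\rho\leq CN\varrho$. So $(M,h,Z)$ satisfies the hypothesis of Proposition \ref{flux} with $\ep=CN^82^{-N}$.

\emph{Step 2: the test function.} Let
\[
\zeta=(C_3r-\dist_h(\cdot,K)-2d)_+,\qquad S=\{\zeta>0\},
\]
with $C_3$ so large that $B^y\subset S$ for all $y\in K$. Then $\langle\nabla d,\nabla\zeta\rangle\leq-1$ almost everywhere on $S\setminus Z$. Let $\chi=\min\{1,(d/(b\varrho)-1)_+\}$, where $b$ is a small dimensional constant. The gradient of $\chi$ is supported in the layer $\{b\varrho\leq d\leq2b\varrho\}$, and $d|\nabla\chi|\leq C$.

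Let $Y$ be the set of $y$ for which $\hB(y,62)$ meets both $S$ and this layer. Put $\phi=\zeta\chi$ and $H=\int_{S\setminus Z}\chi\,d^{1-n}dV_h$. Then
\begin{equation}\label{testflux}
\int d^{1-n}\langle\nabla d,\nabla\phi\rangle\,dV_h\leq-H+Cr\,\nu(Y).
\end{equation}

For $y\in Y$, the oscillation of $\phi$ on $\hB(y,60)$ is at most $C_3r$. Suppose $y\notin Y$ and this oscillation is nonzero. Then $\chi=1$ on $\hB(y,62)$, the oscillation is at most $Cd(y)$, and there is a point $y_0\in S\cap\hB(y,60)$. Let $y_1$ be the midpoint of a shortest $h$-geodesic from $y_0$ to $Z$. The definition of $\zeta$ shows that $B_h(y_1,d(y_0)/10)\subset S\cap\hB(y,62)$. By \eqref{nudouble},
\[
\osc_{\hB(y,60)}\phi\leq\frac C{\nu(\hB(y,62))}\int_{S\cap\hB(y,62)}\chi\,d^{1-n}dV_h .
\]
Fubini's theorem and \eqref{nudouble} now give
\[
\int\osc_{\hB(y,60)}\phi\;d\nu(y)\leq C_4H+C_3r\,\nu(Y),
\]
with $C_4$ independent of $N$. We fix $N$ so that Proposition \ref{flux} holds with $\kappa=1/(2C_4)$. From now on constants may depend on $N$. By \eqref{testflux}, $H\leq Cr\nu(Y)$. Since $d\leq C_3r$ on $S$, it follows that
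\begin{equation}\label{volS}
\Vol_h(S\cap\{\chi=1\})\leq Cr^n\nu(Y).
\end{equation}

\emph{Step 3: conclusion.} The function $\varrho$ is Lipschitz for $h$, and $\hB(y,62)$ has $h$-diameter at most $Cd(y)$. So for small $b$ we have $d\approx b\varrho$ on $Y$. By \eqref{coarse} and \eqref{coarsedist}, both $Y$ and $S\cap\{\chi<1\}$ then lie in
\[
Y'=\bigcup_{z\in Z'}B^z,\qquad Z'=\{z\in Z:\dist_g(z,K)\leq Cr\}.
\]
On $Y'$ we have $\varrho\leq Cr$. Hence \eqref{volS} gives $\Vol_hS\leq Cr^n\int_{Y'}\varrho^{-n}dV_h$. Also $\Vol_gK\leq C\,\Vol_hS$, by \eqref{coarse} and a Vitali covering of $K$ by the balls $B^y$.

Choose disjoint balls $B(z_i,s_0(z_i))$, $z_i\in Z'$, whose fivefold enlargements cover $Y'$. On each enlargement $\varrho\approx\rho\approx s_0(z_i)$. By doubling, the enlargement is covered by at most $C$ balls $B^y$, each of $g$-volume at most $CV(z_i,s_0(z_i))$. By \eqref{coarse} and \eqref{source},
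\[
\int_{Y'}\varrho^{-n}dV_h\leq C\sum_i\theta(z_i,s_0(z_i))\leq C\sum_iE(z_i,s_0(z_i)).
\]
These balls are disjoint and lie within distance $Cr$ of $K$, which completes the proof.
\end{proof}

\section{Proof of results}\label{secproofs}

\subsection{Proof of Theorem \ref{spectral}}
Spectral smallness passes to smaller concentric balls. Apply Proposition \ref{partial} with $\rho\equiv1$, take $T<L^{-2}$, and let $N\to\infty$. The flow is complete by (SBL). \qed

\subsection{Proof of Theorem \ref{BG}}
Rescale so that $R=1$. Let $\rho$ be as in Proposition \ref{weak}, and put $r=1/(4C_2)$ and $s_1=c_1r/100$. Write $\mathcal N(A)$ for the $s_1$-neighborhood of a set $A$. Given $A_0\subset\{\rho\geq r/2\}$, define $A_{j+1}=\mathcal N(A_j)\cap\{\rho\geq r/2\}$. By doubling and a maximal $2s_1$-separated subset of $A_j$, we have $\Vol\,\mathcal N(A_{j+1})\leq C\,\Vol\,\mathcal N(A_j)$. Hence the set of points joined to $A_0$ by a path of length less than $2$ in $\{\rho\geq r/2\}$ has volume at most $C\,\Vol\,\mathcal N(A_0)$.

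Suppose first that $\rho>r/2$ on $B(x,1)$, and take $A_0=\{y\}$. Then $V(x,1)\leq CV(y,s_1)\leq C\theta(y,s)$ for all $s\leq1$, by \eqref{rhoreg} and \eqref{regBG}.

Otherwise take $A_0=\{\rho=r/2\}\cap B(x,1)$ and $K=\{\rho\leq r\}\cap\overline B(x,\frac32)$. Each point of $B(x,1)\setminus K$ is joined to $A_0$ by a path as above, and $\mathcal N(A_0)\subset K$. So Proposition \ref{weak} gives $V(x,1)\leq C\,\Vol K\leq CE(x,2)$.

The last assertion of the theorem follows by letting $s\to0$. \qed

\subsection{Proof of Theorem \ref{main}}
For small $\delta$, Theorem \ref{BG} and \eqref{hyp} give
\begin{equation}\label{allscales}
V(x,1)\leq C\theta(x,s),\qquad\text{and hence}\qquad\sK(x,s)\leq C\ep,
\end{equation}
for all $x\in M$ and $s\leq1$. By Proposition \ref{selfimprove}, all balls of radius at most $c_0$ are regular. They are therefore spectrally $C\ep$-small. Proposition \ref{partial} with $\rho\equiv c_0$ gives a flow on $[0,T]$, $T=T_1c_0^2$, with $|\Rm|\leq C\ep/t$. It is complete by (SBL).

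After rescaling, Lemma \ref{distortion} applies to every ball $B(x,c_0)$, with $C\ep$ in place of $\ep$. Part (b) is the distance estimate. Part (c) and Bishop's inequality for $g(r^2)$ give the upper volume bound.

Part (c) and \eqref{allscales} also give $\theta_t(x,\sqrt t)\geq cV(x,1)$. A complete metric with $|\Rm|\leq cr^{-2}$ has $\inj(x)\geq c\,\theta(x,r)r$, by \cite[Theorem 4.3]{CGT}. This yields the injectivity radius bound.

Finally, by doubling, $B(x,1)$ is covered by at most $C$ balls $B(y,c_0/20)$, and $\theta(y,c_0)\leq CV(x,1)$ for each. By (b), each lies in $B_t(y,c_0/6)$. Summing (a) over these balls gives the third line of \eqref{conc}. \qed

\subsection{Proof of Corollary \ref{entropy}}
We recall Perelman's noncollapsing argument in order to track the constant. The entropy bound says that
\[
\int\big(4s|\nabla u|^2-u^2\log u^2\big)\,dV_g-n-\tfrac n2\log(4\pi s)\geq-A
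\]
for $s\leq\tau$ and $u\in W_0^{1,2}(B(x,1))$ with $\int u^2=1$. For $r\leq R$, take $s=r^2$ and a normalized cutoff function of $B(x,r)$. Jensen's inequality gives
\[
-A\leq16\frac{V(x,r)}{V(x,r/2)}+\log\theta(x,r).
\]
Use this for the largest $r=2^{-j}R$ with $\theta(x,r/2)\geq\frac12\theta(x,r)$. We get $\theta(x,R)\geq\theta(x,r)\geq ce^{-A}$.

Thus $R^{-2}g$ satisfies \eqref{hyp} with $Ce^{2A/n}\ep$ in place of $\ep$. Theorem \ref{main} gives the flow and the first two estimates. For the third, work with the rescaled flow and let $\overline E(t)=\sup_x\int_{B(x,1)}|\Rm|_t^p\,dV_t$. This is bounded, by \eqref{conc} and because $V(x,1)\leq C$ by \eqref{allscales}. Integrating \eqref{energy} and summing over the covering used above gives $\overline E(t)\leq C\overline E(0)+C\int_0^t\overline E$. Hence $\overline E(t)\leq C\ep^p$. \qed

\subsection{Proof of Theorem \ref{rigidity}}
For (a), rescale to diameter $1$. Then \eqref{hyp} holds with $\ep=\delta$. By \eqref{conc}, $g(T)$ has $|\Rm|\leq C\delta$ and diameter at most $C$. By the Gromov--Ruh theorem \cite{Gromov,Ruh}, a closed manifold with $\operatorname{diam}^2\sup|\Rm|$ small in terms of $n$ is an infranilmanifold.

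For (b), let $v=\limsup_{R\to\infty}\theta(x_0,R)$. For small $\delta$, Theorem \ref{BG} shows that $v$ is finite and that
\[
0<cv\leq\theta(y,s)\leq C\qquad\text{for all }y\in M,\ s>0 .
\]
A complete flat manifold with Euclidean volume growth is $\R^n$. So we may assume that $\ep:=(v^{-1}\int_M|\Rm|^p)^{1/p}$ is positive. Then $\sK\leq C\ep$ for all balls, and all balls are regular. Proposition \ref{partial} with $\rho\equiv\infty$ gives a complete flow on $[0,\infty)$ with $|\Rm|\leq C\ep/t$. Applying Lemma \ref{distortion} to arbitrarily large balls gives
\begin{equation}\label{global}
\sup_t\int_M|\Rm|^p\,dV_t+\int_0^\infty\!\!\int_M|\Rm|^{p+1}dV_t\,dt\leq C\ep^p,\qquad\big|d_t^{2/n}-d_0^{2/n}\big|\leq C\ep t^{1/n}.
\end{equation}
It also gives $\theta_t(x,\sqrt t)\geq cv$, so $\inj_t\geq cv\sqrt t$. By \eqref{MV},
\[
\sup_M(t|\Rm|_t)^{p+1}\leq Cv^{-1}\int_{t/2}^t\int_M|\Rm|^{p+1}dV_s\,ds\longrightarrow0\qquad\text{as }t\to\infty .
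\]

By \eqref{global} and H\"older's inequality, $|\frac d{dt}(\Vol_t\Omega)^{2/n}|\leq C\ep$ for bounded open sets $\Omega$. Suppose $t=\xi^nr^2$ with $\xi$ small. Combining this with the distance estimate gives
\begin{equation}\label{sandwich}
V_t(x,(1-C\xi)r)-C\xi r^n\leq V(x,r)\leq V_t(x,(1+C\xi)r)+C\xi r^n .
\end{equation}
For any $t_i\to\infty$ and $x_i\in M$, a subsequence of $(M,t_i^{-1}g(t_i),x_i)$ therefore converges smoothly to a complete flat manifold with Euclidean volume growth, that is, to $\R^n$. Letting $r\to\infty$ and then $\xi\to0$ in \eqref{sandwich} shows that $\theta(x,r)\to\omega_n$ uniformly in $x$. In particular $v=\omega_n$, so $\ep\approx\|\Rm\|_{L^{n/2}(M)}$.

The same convergence shows that $m_t(x,\sqrt t)=1$ for large $t$. This number is nondecreasing in $t$, as shown in the proof of Proposition \ref{selfimprove}. So it equals $1$ for all $t$, and $\inj_t\geq\frac12\sqrt t$. For $t=4r^2$, volume comparison gives $|\theta_t(x,r)-\omega_n|\leq C\ep$. Lemma \ref{distortion}(c) then gives $|\theta(x,r)-\omega_n|\leq C\ep$.

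Finally, by \eqref{global}, each compact set lies in $B_t(x_0,\frac12\sqrt t)$ for large $t$, and this ball is diffeomorphic to $\R^n$. A manifold in which every compact set has a neighborhood diffeomorphic to $\R^n$ is itself diffeomorphic to $\R^n$, by the Brown--Stallings theorem; see \cite{Milnor}. \qed

\end{document}
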